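\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dH}{\,d\mathcal{H}^1}

\title[The maximal deflection of a clamped plate]
{The Weinberger--Talenti Comparison Principle for the Maximal Deflection of a Clamped Plate}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
By work of Weinberger (1962) and Talenti (1976), symmetrizing a membrane together with its load can only increase the maximal
deflection. We prove that the same is true of a clamped plate, for every planar open set of finite area and every integrable
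load of arbitrary sign, and we determine the cases of equality. In particular, among uniformly loaded clamped plates of given
area, the disk alone has the largest maximal deflection. For nonnegative deflections we also obtain Talenti's pointwise
inequality. The main new ingredient is a Bonnesen-type inequality for the diagonal of the biharmonic Green function.
\end{abstract}

\maketitle

\section{Main Result}\label{Sec:1}

Two classical lines of research lead to the question treated in this paper. The first concerns membranes. If $-\Delta u=f$ in
$\Omega$ with zero boundary values, and $v$ solves the Schwarz symmetrized problem, then $\max|u|\leq\max v$. This goes back to
H.F.~Weinberger \cite{We}, and G.~Talenti \cite{Ta1} refined it to the pointwise inequality $u^\ast\leq v$. The second is the
isoperimetric theory of the clamped plate, which grew out of Rayleigh's conjecture through the work of G.~Szeg\H{o} \cite{Sz},
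G.~Talenti \cite{Ta2}, N.~Nadirashvili \cite{Na}, and M.~Ashbaugh and R.~Benguria \cite{AB}. To our knowledge it has remained
open whether the comparison of maximal deflections holds for plates, even in its simplest instance: {\it of all uniformly loaded
clamped plates of given area, does the circular one sag the most?}

We answer this question affirmatively for arbitrary loads. Below, $\Omega^\ast$ is the open disk centered at the origin with area
$|\Omega|$, and $f^\ast$ is the symmetric decreasing rearrangement of $|f|$. Loads and deflections are real-valued.

\begin{theorem}[\underline{Comparison Principle for Clamped Plates}]\label{MAIN}
Let $\Omega\subseteq\R^2$ be a nonempty open set of finite area and let $f\in L^1(\Omega)$. Denote by $u\in H^2_0(\Omega)$ and
$v\in H^2_0(\Omega^\ast)$ the weak solutions of
\begin{equation}\label{BVP}
\left\{\begin{array}{ll}
\Delta^2u=f&\text{in }\Omega,\\[2pt] u=\partial_\nu u=0&\text{on }\partial\Omega,
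\end{array}\right.
\qquad\qquad
\left\{\begin{array}{ll}
\Delta^2v=f^\ast&\text{in }\Omega^\ast,\\[2pt] v=\partial_\nu v=0&\text{on }\partial\Omega^\ast.
\end{array}\right.
\end{equation}
Then
\begin{equation}\label{SUP}
\max_\Omega|u|\leq v(0)=\max_{\Omega^\ast}v.
\end{equation}
Moreover, the following statements hold.
\begin{enumerate}[label=\textit{(\roman*)}]
\item\label{it1} If $f\neq0$, equality occurs in \eqref{SUP} if and only if, after a translation, $\Omega=\Omega^\ast$ and
either $f=f^\ast$ or $f=-f^\ast$ almost everywhere.

\item\label{it2} The Green function $G_\Omega$ of the first problem in \eqref{BVP} satisfies
\begin{equation}\label{GREEN}
\int_\Omega\Phi\big(|G_\Omega(x,y)|\big)\,dy\leq\int_{\Omega^\ast}\Phi\big(G_{\Omega^\ast}(0,y)\big)\,dy
\end{equation}
for each $x\in\Omega$ and each convex function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$.

\item\label{it3} If $u\geq0$ in $\Omega$, and $f\in L^q_{\rm loc}(\Omega)$ for some $q>1$, then
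\begin{equation}\label{POINT}
u^\ast\leq v\quad\text{at every point of }\,\Omega^\ast.
\end{equation}
\end{enumerate}

In particular, whenever $|f|\leq1$ one has
\begin{equation}\label{UNIF}
\max_\Omega|u|\leq\frac{|\Omega|^2}{64\pi^2},
\end{equation}
with equality exactly when $\Omega$ is a disk and $f\equiv1$ or $f\equiv-1$.
\end{theorem}

No regularity, boundedness, or connectivity is required of $\Omega$, and only item \ref{it3} carries a sign hypothesis. This
matters because the plate equation has no maximum principle. Its Green function changes sign in eccentric ellipses \cite{Ga},
and even a uniform load may produce a sign-changing deflection \cite{GS}. The hypothesis in \ref{it3} is of the kind Szeg\H{o}
imposed on the first eigenfunction in \cite{Sz}. We do not know whether \eqref{POINT} holds without it.

The closest earlier results are recent. Ashbaugh--Bucur--Laugesen--Leylekian \cite{ABLL} proved that the ball maximizes the
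{\it mean} deflection under a uniform load and, in the plane, the compliance $\int fu$ under loads with $|f|\leq1$.
Bucur--Laugesen \cite{BL1}, \cite{BL2} showed that the disk minimizes the clamped quotient $\|\Delta w\|_{L^q}/\|w\|_{L^p}$ for all
$p,q\in[1,\infty]$; see also Leylekian \cite{Le} for $p=q$, and \cite{DSZ}, \cite{Su} for Rayleigh's conjecture beyond dimension
three. The cases $(p,q)=(\infty,2)$ and $(p,q)=(1,2)$ together give \eqref{UNIF} with an extra factor $2/\sqrt3$. All these results
concern quantities defined by a minimum principle. The number $u(x)$ is instead the energy inner product of the responses to two
{\it different} loads, $f$ and a point mass at $x$, and the factor $2/\sqrt3$ is the loss in the Cauchy--Schwarz inequality.

To remove this loss we bound from {\it below} the energy of a weighted difference of the two responses, using a trial function
supported in the largest disk centered at $x$ and contained in $\Omega$. Deriving pointwise bounds from energy inequalities is a
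classical device; cf.\ Diaz--Greenberg \cite{DG}. If the inscribed disk misses a fraction $\delta$ of the area, our trial function
leaves an error of order $\delta^3$. Theorem~\ref{BONN} shows that the isoperimetric deficit of $G_\Omega(x,x)$ always exceeds this
error. Item \ref{it3} has a separate proof, based on a differential inequality for the integral of $|\nabla u|^3$ over level curves.

\section{Background Material}\label{Sec:2}

Identify $\R^2$ with $\mathbb{C}$, let $\D$ be the unit disk, and write $\partial=\frac12(\partial_1-i\partial_2)$. Let $dx$ denote
Lebesgue measure in the plane and set $dA:=dx/\pi$. Theorem~\ref{MAIN} is invariant under dilations and under multiplication of the
load by a constant. Hence {\it from now on we assume that}
\begin{equation}\label{NORM}
A(\Omega)=1,\qquad\Delta^2u=16f\,\text{ in }\Omega,\qquad\Delta^2v=16f^\ast\,\text{ in }\Omega^\ast=\D.
\end{equation}

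The space $H^2_0(\Omega)$ is the closure of the real-valued functions of $C^\infty_c(\Omega)$ in $H^2(\R^2)$. By Sobolev's embedding,
its elements are continuous in $\R^2$, tend to zero at infinity, and vanish at {\it every} point outside $\Omega$. Since $\Omega$ has
finite area, Poincar\'e's inequality and Plancherel's theorem show that $H^2_0(\Omega)$ is a Hilbert space for
\begin{equation}\label{IP}
\langle w_1,w_2\rangle:=\frac1{16}\int\Delta w_1\,\Delta w_2\,dA,\quad\text{and that}\quad
\|w\|^2:=\langle w,w\rangle=\int_\Omega|\partial^2w|^2\,dA.
\end{equation}
The solution $u$, and the function $G_x:=16\pi\,G_\Omega(x,\cdot)\in H^2_0(\Omega)$ for $x\in\Omega$, are characterized by
\begin{equation}\label{WEAK}
\langle u,w\rangle=\int_\Omega fw\,dA\quad\text{and}\quad\langle G_x,w\rangle=w(x)\quad\text{for each }\,w\in H^2_0(\Omega).
\end{equation}

\begin{definition}\label{DEF-b}
Let $f^\#$ be the nonincreasing rearrangement on $[0,\infty)$ of $|f|$ with respect to $dA$, so that $f^\ast(z)=f^\#(|z|^2)$.
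For $t>0$ set
\begin{equation}\label{Mb}
M(t):=\int_0^tf^\#(s)\,ds,\qquad b(t):=\frac1t\int_0^tM(s)\,ds=\int_0^t\Big(1-\frac st\Big)f^\#(s)\,ds.
\end{equation}
\end{definition}

Thus $\int_E|f|\,dA\leq M(A(E))$ for each measurable $E\subseteq\Omega$. The function $M$ is concave and nondecreasing with
$M(0)=0$, and $b(t)=\int_0^1M(st)\,ds$. Therefore
\begin{equation}\label{bmono}
b(t)\,\text{ is nondecreasing and }\,b(t)/t\,\text{ is nonincreasing on }(0,\infty).
\end{equation}

\begin{lemma}\label{RAD}
For $\beta\in L^2(0,1)$ define
\begin{equation}\label{Wb}
W_\beta(z):=\int_0^1\Big(1-\frac{|z|^2}{t}\Big)_+\beta(t)\,dt,\qquad z\in\mathbb{C}.
\end{equation}
Then $\beta\mapsto W_\beta$ is an isometry of $L^2(0,1)$ onto the radial subspace of $H^2_0(\D)$, and
\begin{equation}\label{Wid}
W_\beta(0)=\int_0^1\beta\,dt,\qquad\int_\D f^\ast W_\beta\,dA=\int_0^1b\beta\,dt.
\end{equation}
If $\beta=0$ on $(\varrho,1)$ then $W_\beta\in H^2_0(\{|z|^2<\varrho\})$. If $\beta\geq0$ then $W_\beta$ is nonnegative and radially
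nonincreasing. Finally, $v=W_b$, and $G_0=W_1$ when $\Omega=\D$.
\end{lemma}

\begin{proof}
If $\beta\in C^\infty_c(0,\varrho)$ then $W_\beta(z)=\omega(|z|^2)$, where $\omega$ is smooth, affine near $0$, zero near $\varrho$ and
beyond, and satisfies $t\omega''(t)=\beta(t)$. Since $\partial^2W_\beta=\bar z^2\omega''(|z|^2)$, we get
$\|W_\beta\|^2=\int_0^1\beta^2\,dt$. The isometry and the support property follow by density. By Taylor's formula, every radial
function $\omega(|z|^2)$ in $C^\infty_c(\D)$ equals $W_\beta$ with $\beta=t\omega''$, which gives surjectivity. The formulas
\eqref{Wid} come from \eqref{Mb} and Fubini's theorem, and the sign properties are evident. The solutions on $\D$ are radial by
uniqueness, so \eqref{WEAK} and \eqref{Wid} identify them.
\end{proof}

Next, suppose $w\in H^2_0(\Omega)\cap C^2(\Omega)$ and put $a(s):=A(\{w>s\})$. For $s>0$ the set $\{w\geq s\}$ is a compact subset of
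$\Omega$. By Sard's theorem, for a.e.\ $s\in(0,\max w)$ the level set $\{w=s\}$ is a nonempty finite union of closed $C^2$ curves on
which $\nabla w\neq0$. The isoperimetric inequality and the coarea formula give, for a.e.\ such $s$,
\begin{equation}\label{ISO}
\mathcal{H}^1(\{w=s\})^2\geq4\pi^2a(s),\qquad J(s):=\int_{\{w=s\}}\frac{d\mathcal{H}^1}{|\nabla w|}\leq-\pi a'(s).
\end{equation}

We also need two elementary facts about a monotone function $\xi$ on an interval $[c,d]$, with $\xi'$ denoting its a.e.\ derivative.
If $\xi$ takes values in $[c_1,d_1]$ and $\Psi\geq0$ is continuous there, then
\begin{equation}\label{M1}
\int_c^d\Psi(\xi)\,|\xi'|\leq\int_{c_1}^{d_1}\Psi.
\end{equation}
If $\xi$ is nondecreasing and $\varphi\geq0$ is absolutely continuous, then
\begin{equation}\label{M2}
\int_c^d(\varphi\xi)'\leq(\varphi\xi)(d)-(\varphi\xi)(c).
\end{equation}

\section{The Compliance under an Arbitrary Load}\label{Sec:3}

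The next proposition is a version, for general loads, of the planar compliance inequality in \cite{ABLL}, and is in the spirit of
the paired comparison of \cite{BL1}, \cite{BL2}. As in those papers, the proof begins with Talenti's argument on the two nodal sets
\cite{Ta2} and the signed rearrangement of the Laplacian.

\begin{proposition}\label{COMP}
For each $w\in H^2_0(\Omega)$ one has $\int_\Omega|fw|\,dA\leq\|w\|\,\|b\|_{L^2(0,1)}$. Consequently,
\begin{equation}\label{COMP2}
\|u\|^2\leq\int_0^1b(t)^2\,dt.
\end{equation}
\end{proposition}

\begin{proof}
Inequality \eqref{COMP2} follows by taking $w=u$. For the first claim we may assume, by truncation and density, that $f$ is bounded
and $w\in C^\infty_c(\Omega)$.

\medskip
{\bf Step one:} {\tt Reduction to an interval.} Let $H$ be the primitive, with $H(0)=0$, of the signed nonincreasing rearrangement on
$(0,1)$ of $h:=-\frac14\Delta w$. Since $\int_\Omega h\,dA=0$, the function $H$ is concave and nonnegative, $H(1)=0$, and
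$\int_0^1(H')^2\,dt=\|w\|^2$. Also,
\[
-H\big(1-A(E)\big)\leq\int_Eh\,dA\leq H\big(A(E)\big)\quad\text{for each measurable }E\subseteq\Omega.
\]
Put $a_\pm:=A(\{\pm w>0\})$, and let $M_\pm$ be defined as in \eqref{Mb} for the loads $f\mathbf{1}_{\{\pm w>0\}}$. By the divergence
theorem, $\int_{\{w=s\}}|\nabla w|\dH\leq4\pi H(a(s))$. Hence \eqref{ISO} and the Cauchy--Schwarz inequality give
$1\leq-a'H(a)/a$ a.e.\ on $(0,\max w)$. By \eqref{M1},
\[
\int_\Omega|f|\,w_+\,dA\leq\int_0^{\max w}M_+(a(s))\,ds\leq\int_0^{a_+}\frac{M_+(t)}{t}H(t)\,dt.
\]
The same argument applies to $-w$, with $H(1-t)$ in place of $H(t)$. Adding the two bounds,
\begin{equation}\label{kH}
\int_\Omega|fw|\,dA\leq\int_0^1kH\,dt,\qquad
k(t):=\frac{M_+(t)}{t}\mathbf{1}_{(0,a_+)}(t)+\frac{M_-(1-t)}{1-t}\mathbf{1}_{(1-a_-,1)}(t).
\end{equation}
For bounded functions $k_1,k_2$ on $(0,1)$ with primitives $K_1,K_2$, set
\begin{equation}\label{Edef}
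\mathcal{E}(k_1,k_2):=\int_0^1K_1K_2-\int_0^1K_1\int_0^1K_2=\int_0^1\!\!\int_0^1\big(\min\{s,t\}-st\big)k_1(s)k_2(t)\,ds\,dt.
\end{equation}
Integrating by parts in \eqref{kH} and using $\int_0^1H'=0$, we obtain $\int_\Omega|fw|\,dA\leq\mathcal{E}(k,k)^{1/2}\|w\|$.

\medskip
{\bf Step two:} {\tt Rearranging end intervals.} Call $S$ an {\it end set} if $S=(0,\alpha)\cup(1-\gamma,1)$ with $\alpha,\gamma\geq0$
and $\alpha+\gamma\leq1$. We claim that end sets $S_j$ of length at most $\ell_j\leq1$ satisfy
\begin{equation}\label{END}
\mathcal{E}(\mathbf{1}_{S_1},\mathbf{1}_{S_2})\leq\mathcal{E}(\mathbf{1}_{(0,\ell_1)},\mathbf{1}_{(0,\ell_2)}).
\end{equation}
By \eqref{Edef}, the left side equals $\int_{S_1}\psi$ for a nonnegative concave function $\psi$ determined by $S_2$. The complement
of $S_1$ is an interval, and the integral of $\psi$ over a sliding interval of fixed length is a concave function of its position.
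Hence the left side does not decrease when $S_1$ is replaced by a suitable one of the intervals $(0,\ell_1)$ and $(1-\ell_1,1)$.
We then do the same with $S_2$. By the symmetry $t\mapsto1-t$, it remains to check that
\[
\mathcal{E}\big(\mathbf{1}_{(0,\ell_1)},\,\mathbf{1}_{(0,\ell_2)}-\mathbf{1}_{(1-\ell_2,1)}\big)\geq0.
\]
Here both primitives $K_1,K_2$ are concave, and $K_2(t)=K_2(1-t)$. So in the first formula of \eqref{Edef} we may replace $K_1$ by
$\frac12(K_1(t)+K_1(1-t))$. Both functions are then nonincreasing functions of $|t-\frac12|$, and Chebyshev's integral inequality
proves \eqref{END}.

\medskip
{\bf Step three:} {\tt Conclusion.} Let $k_0(t):=M(t)/t$, which is nonincreasing, and for $\lambda>0$ let $\ell(\lambda)$ be the
length of $\{t\in(0,1):k_0(t)\geq\lambda\}$. Since $M_\pm(t)/t$ are continuous and nonincreasing, $\{k>\lambda\}$ is an end set
$(0,\alpha)\cup(1-\gamma,1)$, and
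\[
M(\alpha+\gamma)\geq M_+(\alpha)+M_-(\gamma)\geq\lambda(\alpha+\gamma).
\]
Thus $\alpha+\gamma\leq\ell(\lambda)$. The layer cake formula and \eqref{END} give $\mathcal{E}(k,k)\leq\mathcal{E}(k_0,k_0)$.
Finally, since $M=b+tb'$,
\[
\mathcal{E}(k_0,k_0)=2\int_0^1(1-t)Mb\,dt=\int_0^1\big[2(1-t)b^2+t(1-t)(b^2)'\big]\,dt=\int_0^1b^2\,dt.\qedhere
\]
\end{proof}

\section{A Bonnesen-Type Inequality for the Green Function}\label{Sec:4}

We use two integral representations. The first is the classical one furnished by the fundamental solution of $\partial^2$. The second
has its kernel supported in a half-plane, like the cone formulas of Sobolev and Smith \cite{Sm}.

\begin{lemma}\label{REP}
For each real number $y\geq0$ define the bounded kernels
\[
a_y(z):=\frac{\bar z}{z}\cdot\frac{z-y}{\bar z-y},\qquad c_y(z):=\frac{\bar z}{z}\cdot\frac{(\re z-y)_+}{\bar z-y},
\]
so that $a_0=1$. Given $w\in H^2_0(\Omega)$, put $F_w:=(z/\bar z)\,\partial^2w$. Then
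\begin{equation}\label{REP2}
w(y)=\re\int_\Omega a_yF_w\,dA=4\re\int_\Omega c_yF_w\,dA.
\end{equation}
Furthermore, $|1-2c_y|\leq1$ almost everywhere.
\end{lemma}

\begin{proof}
Since $\Omega$ has finite area, it suffices to treat $w\in C^\infty_c(\Omega)$. Let $\Pi:=\{\re z>y\}$. The functions
$(z-y)/(\bar z-y)$ and $(\re z-y)_+/(\bar z-y)$ belong to $W^{1,1}_{\rm loc}(\R^2)$, and their $\partial$-derivatives are
$1/(\bar z-y)$ and $\frac12\mathbf{1}_\Pi/(\bar z-y)$. Hence
\[
\int a_yF_w\,dA=-\int_{\mathbb{C}}\frac{\partial w}{\bar z-y}\,dA,\qquad
\int c_yF_w\,dA=-\frac12\int_\Pi\frac{\partial w}{\bar z-y}\,dA.
\]
In polar coordinates $z=y+se^{i\theta}$ we have $\re[\partial w/(\bar z-y)]=\partial_sw/(2s)$, because $w$ is real. Integration along
rays gives \eqref{REP2}.

On $\Pi$ we have $|\theta|<\pi/2$ and $c_y=\cos\theta\,e^{i(\theta-2\arg z)}$. As $y\geq0$, the angle $\arg z$ lies between $0$ and
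$\theta$, so $|\theta-2\arg z|\leq|\theta|$. Therefore $\re c_y\geq\cos^2\theta=|c_y|^2$, which means $|1-2c_y|\leq1$. Off $\Pi$ we
have $c_y=0$.
\end{proof}

The next kernel pairs a point $r$ with its reflection $1/r$ in the unit circle.

\begin{lemma}\label{KAPPA}
Let $r\in(0,1)$, $\varrho:=r^2$, $\delta:=1-\varrho$, and $\kappa:=a_r-\varrho\,a_{1/r}-\delta$. Then
\begin{equation}\label{KID}
2\delta\re\kappa(z)=(|z|^2-1)\,|\kappa(z)|^2\quad\text{for a.e. }z\in\mathbb{C}.
\end{equation}
The mean value of $|\kappa|^2$ on the circle $|z|^2=t$ equals $2\delta^2/(1-t)$ for $0<t<\varrho$, and $2\delta\varrho/t$ for
$\varrho<t<1/\varrho$, $t\neq1$.
\end{lemma}

\begin{proof}
Since $a_y-1=y(z-\bar z)/[z(\bar z-y)]$ and $\kappa=(a_r-1)-\varrho(a_{1/r}-1)$, we find
\[
\kappa=\frac{2ir\delta\im z}{N},\qquad N:=z(\bar z-r)(1-r\bar z)=(1+\varrho)|z|^2-r|z|^2\bar z-rz.
\]
As $\im N=r(|z|^2-1)\im z$, it follows that
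\[
\re\kappa=\frac{2\varrho\delta(|z|^2-1)(\im z)^2}{|N|^2},\qquad|\kappa|^2=\frac{4\varrho\delta^2(\im z)^2}{|N|^2},
\]
which proves \eqref{KID}. Expanding $a_y=(1-y/z)/(1-y/\bar z)$ in a geometric series shows that its mean value on $|z|^2=t\neq y^2$
is $(1-y^2/t)_+$. So the mean value of $\kappa$ is $-\delta$ for $t<\varrho$, and $\varrho(t-1)/t$ for $\varrho<t<1/\varrho$. Now apply
\eqref{KID}.
\end{proof}

Taking $y=0$ in \eqref{REP2} recovers the sharp bound $G_x(x)\leq1$, which is the case $(p,q)=(\infty,2)$ of
\cite[Theorem~1]{BL2}. We need the following quantitative form.

\begin{theorem}\label{BONN}
Assume $A(\Omega)=1$. Let $x\in\Omega$ and suppose $\varrho:=\operatorname{dist}(x,\partial\Omega)^2<1$. Then
\begin{equation}\label{BONN2}
1-G_x(x)>\frac{(1-\varrho)^3}{4(1+\varrho+\varrho^2)}.
\end{equation}
\end{theorem}

\begin{proof}
After a rigid motion, $x=0$ and $r:=\sqrt\varrho$ lies on $\partial\Omega$. Write $w:=G_0$ and $g:=w(0)=\|w\|^2$, and note that
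$w(r)=0$. With $\delta$ and $\kappa$ as in Lemma~\ref{KAPPA}, set
\[
\tau:=\tfrac12\delta^2,\qquad T:=1+\tau,\qquad\Lambda:=\int_\Omega\big|1-\tfrac12\delta\kappa\big|^2\,dA.
\]
Observe that $T\leq1+\delta\leq1/\varrho$ and $T+\varrho\delta=\frac12(3-\varrho^2)$.

\medskip
{\bf Step one:} {\tt Eliminating the reflected point.} By \eqref{REP2}, \eqref{IP}, and the Cauchy--Schwarz inequality,
\begin{align*}
Tg+\tfrac12\varrho\delta\,w(1/r)&=\re\int_\Omega\big(1-\tfrac12\delta\kappa\big)F_w\,dA\leq\sqrt{\Lambda g},\\
g-\tfrac12w(1/r)&=\re\int_\Omega(1-2c_{1/r})F_w\,dA\leq\sqrt g.
\end{align*}
Add $\varrho\delta$ times the second line to the first. This gives
\[
(T+\varrho\delta)^2g\leq\big(\sqrt\Lambda+\varrho\delta\big)^2\leq(T+\varrho\delta)\Big(\frac\Lambda T+\varrho\delta\Big),
\]
and therefore
\begin{equation}\label{gL}
1-g\geq\frac{T^2-\Lambda}{T(T+\varrho\delta)}.
\end{equation}

\medskip
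{\bf Step two:} {\tt Estimating $\Lambda$.} By \eqref{KID},
$|1-\frac12\delta\kappa|^2=1+\frac12(T-|z|^2)|\kappa|^2$. Since $A(\Omega)=1$ and $T\leq1/\varrho$, Lemma~\ref{KAPPA} yields a bound
that no longer involves $\Omega$:
\begin{align*}
\Lambda&\leq1+\frac12\int_{\{|z|^2<T\}}(T-|z|^2)|\kappa|^2\,dA
=1+\delta^2\int_0^\varrho\frac{T-t}{1-t}\,dt+\delta\varrho\int_\varrho^T\frac{T-t}{t}\,dt\\
&\leq1+\delta\Big[\varrho\ln\frac1\varrho+\tau\Big(\delta\ln\frac1\delta+\varrho\ln\frac1\varrho\Big)+\frac{\varrho\tau^2}{2}\Big].
\end{align*}
The last step uses only $\int_1^T(T-t)\,dt/t\leq\tau^2/2$. Next,
\[
\varrho\ln\frac1\varrho=\delta-\sum_{j=2}^\infty\frac{\delta^j}{j(j-1)}\leq\delta-\frac{\delta^2}2-\frac{\delta^3}6,\qquad
\delta\ln\frac1\delta+\varrho\ln\frac1\varrho\leq\ln2<\frac7{10}.
\]
Since $T^2=1+\delta^2+\frac14\delta^4$, we arrive at
\begin{equation}\label{Qdef}
4(T^2-\Lambda)\geq\delta^3Q,\qquad Q:=\frac35+\frac53\delta-\frac12\varrho\delta^2>0.
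\end{equation}

\medskip
{\bf Step three:} {\tt Conclusion.} From \eqref{gL}, \eqref{Qdef}, and $T\leq T+\varrho\delta$ we get
$1-g\geq\delta^3Q/(3-\varrho^2)^2$. Using $(1+\varrho+\varrho^2)\delta=1-\varrho^3$, we compute
\begin{align*}
4(1+\varrho+\varrho^2)Q&=\tfrac{12}5(1+\varrho+\varrho^2)+(1-\varrho^3)\big(\tfrac{20}3-2\varrho\delta\big)\\
&\geq\tfrac{12}5(1+\varrho+\varrho^2)+\tfrac{20}3(1-\varrho^2)-2\varrho\\
&\geq\tfrac{136}{15}-\tfrac{64}{15}\varrho^2>9-5\varrho^2\geq(3-\varrho^2)^2.
\end{align*}
This proves \eqref{BONN2}.
\end{proof}

\section{Level Curves of Nonnegative Deflections}\label{Sec:5}

This section is used only for item \ref{it3} of Theorem~\ref{MAIN}. Assume throughout it that $f\in L^q_{\rm loc}(\Omega)$ for some
$q>1$, that $u\geq0$, and that $m:=\max u>0$. By interior regularity, $u\in W^{4,q}_{\rm loc}(\Omega)\subseteq C^2(\Omega)$. Let $a(s)$
and $J(s)$ be as in \eqref{ISO} with $w=u$, and define
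\begin{equation}\label{Idef}
I(s):=-\int_{\{u>s\}}\operatorname{div}\big(|\nabla u|^2\nabla u\big)\,dx,\qquad s\geq0.
\end{equation}

\begin{lemma}\label{LEVEL}
The function $I$ is nonnegative, belongs to $W^{2,1}(0,\infty)$, and satisfies $I(0)=I(m)=I'(m)=0$. For a.e.\ $s\in(0,m)$ one has
\begin{equation}\label{ODE}
IJ^3\geq16\pi^4a^2\qquad\text{and}\qquad\frac{I''}{3}\geq\frac{(I')^2}{9I}+\frac{32\pi^2}{9J}-16\pi M(a).
\end{equation}
\end{lemma}

\begin{proof}
The field $|\nabla u|^2\nabla u$ lies in $W^{1,1}(\R^2)$, and its divergence vanishes a.e.\ on $\{\nabla u=0\}$, hence a.e.\ on
$\{u=0\}$. As $u\geq0$, it follows that $I(0)=0$. This is the only use of the sign hypothesis. By the coarea formula, $I$ is absolutely
continuous. Write $u_{\nu\nu}$ and $u_{\tau\tau}$ for the diagonal entries of the Hessian in the directions normal and tangent to the
level curve. For a.e.\ $s>0$,
\begin{equation}\label{II}
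I(s)=\int_{\{u=s\}}|\nabla u|^3\dH,\qquad I'(s)=\int_{\{u=s\}}|\nabla u|\,(3u_{\nu\nu}+u_{\tau\tau})\dH.
\end{equation}
Thus $I\geq0$, and the first inequality in \eqref{ODE} follows from \eqref{ISO} and H\"older's inequality.

Let $\phi(s):=\int_0^s\psi$ with $\psi\in C^\infty_c(0,\infty)$, and put $e:=\frac13(\Delta u)^2+\frac23|\nabla^2u|^2$. We use the
following identity, familiar from the theory of thin films \cite{DGG}:
\begin{equation}\label{DGG}
\int\Delta u\,\Delta\big(\phi(u)\big)\,dx=\int\Big[\psi(u)\,e-\tfrac13\psi''(u)|\nabla u|^4\Big]\,dx.
\end{equation}
For smooth $u$, the difference of the two integrands is the divergence of the compactly supported field
\[
\tfrac13\psi'(u)|\nabla u|^2\nabla u+\tfrac23\psi(u)\big(\Delta u\,\nabla u-\nabla^2u\,\nabla u\big),
\]
and the case $u\in C^2(\Omega)$ follows by mollification. The left side of \eqref{DGG} equals $16\int f\phi(u)\,dx$. Since $e=0$ a.e.\ on
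$\{\nabla u=0\}$, the coarea formula turns \eqref{DGG} into
\begin{equation}\label{Ipp}
\frac{I''(s)}3=\int_{\{u=s\}}\frac{e}{|\nabla u|}\dH-16\int_{\{u>s\}}f\,dx
\end{equation}
in the sense of distributions on $(0,\infty)$. The right side is integrable, so $I\in W^{2,1}(0,\infty)$. As $I$ vanishes on
$[m,\infty)$, we get $I(m)=I'(m)=0$.

Finally, $e\geq\frac19(3u_{\nu\nu}+u_{\tau\tau})^2+\frac89u_{\tau\tau}^2$. The level curve has curvature $|u_{\tau\tau}|/|\nabla u|$, and
the total curvature of a closed curve is at least $2\pi$. So the Cauchy--Schwarz inequality and \eqref{II} give
\[
(I')^2\leq I\int_{\{u=s\}}\frac{(3u_{\nu\nu}+u_{\tau\tau})^2}{|\nabla u|}\dH,\qquad
4\pi^2\leq J\int_{\{u=s\}}\frac{u_{\tau\tau}^2}{|\nabla u|}\dH.
\]
Inserting these bounds and $\int_{\{u>s\}}f\,dx\leq\pi M(a(s))$ into \eqref{Ipp} finishes the proof.
\end{proof}

\begin{proposition}\label{TAL}
For each $s_0\in(0,m)$ one has
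\begin{equation}\label{TAL2}
s_0\leq\int_0^1\Big(1-\frac{a(s_0)}{t}\Big)_+b(t)\,dt.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step one:} {\tt A change of variables.} Fix $\eta>0$, and for $s\in[0,m]$ set
\[
\zeta:=\Big(\frac{I}{16\pi}+\eta^6\Big)^{1/3},\qquad\xi:=a^{1/3}+\eta,\qquad\sigma(s):=\int_s^m\frac{ds'}{3\zeta(s')}.
\]
Regard $\zeta$ and $\xi$ as functions of $\sigma\in[0,X]$, where $X:=\sigma(0)$, and denote $d/d\sigma=-3\zeta\,d/ds$ by a dot. Then
$\zeta\in W^{2,1}(0,X)$ is positive, $\zeta(0)=\zeta(X)=\eta^2$, and $\dot\zeta(0)=0$. The function $\xi$ is nondecreasing, with
$\xi(0)=\eta$ and $\xi\leq1+\eta$. By \eqref{ISO} and the first inequality in \eqref{ODE},
\[
\dot\xi\geq\frac{\zeta J}{\pi a^{2/3}}\geq1,\quad\text{and hence}\quad\frac1J\geq\frac{\zeta}{\pi\xi^2\dot\xi}\quad\text{a.e.}
\]
A direct computation gives $\frac{16\pi}{9}\ddot\zeta=\frac13I''-(I')^2/[9(I+16\pi\eta^6)]$. So the second inequality in \eqref{ODE}
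implies
\begin{equation}\label{ODE2}
\ddot\zeta\geq\frac{2\zeta}{\xi^2\dot\xi}-9M(\xi^3)\quad\text{a.e. on }(0,X).
\end{equation}

\medskip
{\bf Step two:} {\tt The first integration.} Put $p:=2\zeta/\xi-\dot\zeta$. By \eqref{ODE2} and $\dot\xi+1/\dot\xi\geq2$,
\[
\dot p\leq\frac{2\dot\zeta}{\xi}-\frac{2\zeta}{\xi^2}\Big(\dot\xi+\frac1{\dot\xi}\Big)+9M(\xi^3)\leq9M(\xi^3)-\frac{2p}\xi\quad\text{a.e.}
\]
The function $P(y):=3y\,b(y^3)$ is nonnegative and nondecreasing, and $P'(y)=9M(y^3)-2P(y)/y$. Since $\dot\xi\geq1$, the derivative of
$P(\xi)$ is at least $P'(\xi)$ a.e. Therefore
\[
\big(p-P(\xi)\big)\exp\Big(\int_0^\sigma\frac2\xi\Big)
\]
has a nonpositive derivative a.e. By \eqref{M2}, applied to the nondecreasing functions $-2/\xi$ and $P(\xi)$, it is nonincreasing.
As $p(0)=2\eta$, we conclude that
\begin{equation}\label{pP}
p\leq P(\xi)+2\eta\quad\text{on }[0,X].
\end{equation}

\medskip
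{\bf Step three:} {\tt The second integration.} Let $\sigma_0:=\sigma(s_0)$ and $\xi_0:=a(s_0)^{1/3}+\eta$. The function
$Z(y):=y-\xi_0^3/y^2$ is increasing, vanishes at $\xi_0$, and satisfies $Z'=3-2Z/y$. Hence, a.e.\ on $(\sigma_0,X)$,
\[
\frac{d}{d\sigma}\big(\zeta Z(\xi)\big)\geq\dot\zeta Z(\xi)+\zeta Z'(\xi)=3\zeta-pZ(\xi).
\]
Integrate using \eqref{M2}, then apply \eqref{pP}, the bound $\dot\xi\geq1$, and \eqref{M1}. We obtain
\[
s_0=\int_{\sigma_0}^X3\zeta\,d\sigma\leq\eta^2(1+\eta)+\int_{\xi_0}^{1+\eta}\big(P(y)+2\eta\big)Z(y)\,dy.
\]
Letting $\eta\to0$ and substituting $t=y^3$ gives \eqref{TAL2}.
\end{proof}

\section{Proof of the Main Result}\label{Sec:6}

\begin{proof}[Proof of Theorem~\ref{MAIN}]
We keep the normalization \eqref{NORM} and assume $f\neq0$, so that $b>0$ on $(0,1)$. By Lemma~\ref{RAD},
$\max v=v(0)=\int_0^1b\,dt$. Fix a point of $\Omega$, translate it to the origin, and set
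$\varrho:=\operatorname{dist}(0,\partial\Omega)^2\in(0,1]$. We shall compare $|u(0)|$ with $v(0)$.

Suppose first that $\varrho=1$. Then the open set $\Omega$ contains $\D$ and has the same area, so $\Omega=\D$. By Lemma~\ref{RAD} and
the Hardy--Littlewood inequality,
\[
|u(0)|=\Big|\int_\D fW_1\,dA\Big|\leq\int_\D f^\ast W_1\,dA=v(0).
\]
Since $W_1$ is positive and strictly radially decreasing in $\D$, equality holds if and only if $f=f^\ast$ or $f=-f^\ast$ a.e.\
(cf.\ \cite[Theorem~3.4]{LL}).

Suppose next that $\varrho<1$. Let $t_0:=\int_\varrho^1t^2\,dt\big/\int_\varrho^1t\,dt$, which lies in $(\varrho,1)$, and put
$\alpha:=b(t_0)>0$. By \eqref{bmono}, the number $b(t)$ lies between $\alpha$ and $\alpha t/t_0$ for each $t>0$. Therefore
\begin{align}\label{LOSS}
\int_\varrho^1(\alpha-b)^2\,dt&\leq\alpha^2\int_\varrho^1\Big(1-\frac t{t_0}\Big)^2dt
=\alpha^2\Big[1-\varrho-\frac{3(1-\varrho^2)^2}{4(1-\varrho^3)}\Big]\nonumber\\
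&=\frac{\alpha^2(1-\varrho)^3}{4(1+\varrho+\varrho^2)}<\alpha^2\big(1-G_0(0)\big),
\end{align}
where the last inequality is Theorem~\ref{BONN}.

Now let $\beta:=(\alpha-b)\mathbf{1}_{(0,\varrho)}$ and $w:=W_\beta$. Since $t_0>\varrho$, we have $\beta\geq0$. By Lemma~\ref{RAD}, the
function $w$ belongs to $H^2_0(\Omega)$ and is nonnegative and radially nonincreasing. The Hardy--Littlewood inequality and \eqref{Wid}
give
\[
\langle\alpha G_0-u,w\rangle=\alpha w(0)-\int_\Omega fw\,dA\geq\int_0^1(\alpha-b)\beta\,dt=\|w\|^2.
\]
Hence $\|w\|\leq\|\alpha G_0-u\|$. Expanding the square and using Proposition~\ref{COMP}, we get
\[
\int_0^\varrho(\alpha-b)^2\,dt\leq\alpha^2G_0(0)-2\alpha u(0)+\int_0^1b^2\,dt.
\]
Adding \eqref{LOSS} to this yields
\[
\alpha^2-2\alpha v(0)+\int_0^1b^2\,dt=\int_0^1(\alpha-b)^2\,dt<\alpha^2-2\alpha u(0)+\int_0^1b^2\,dt,
\]
that is, $u(0)<v(0)$. The same argument applies to $-f$, so $|u(0)|<v(0)$. Since the point was arbitrary and $|u|$ attains its maximum
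in $\Omega$, this proves \eqref{SUP} and item \ref{it1}.

For item \ref{it2}, fix $x\in\Omega$ and $s\geq0$, and let $E:=\{|G_x|>s\}$. Applying \eqref{SUP} to the load
$\mathbf{1}_E\operatorname{sgn}G_x$ gives $\int_E|G_x|\,dA\leq\int_{E^\ast}W_1\,dA$. Subtracting $sA(E)$ from both sides, we obtain
\[
\int_\Omega(|G_x|-s)_+\,dA\leq\int_\D(W_1-s)_+\,dA.
\]
Each admissible $\Phi$ is an integral of the functions $(\,\cdot-s)_+$, $s\geq0$, against a nonnegative measure. So \eqref{GREEN} follows.

For item \ref{it3}, let $z\in\D$ and $0<s_0<u^\ast(z)$. Then $a(s_0)>|z|^2$, so Proposition~\ref{TAL} and \eqref{Wb} give
$s_0\leq W_b(z)=v(z)$. This proves \eqref{POINT}.

Finally, return to the original scaling in \eqref{BVP} and suppose $|f|\leq1$. Since $G_{\Omega^\ast}(0,\cdot)>0$, the value $v(0)$ is
largest exactly when $f^\ast\equiv1$. In that case $v(z)=(R^2-|z|^2)^2/64$ with $\pi R^2=|\Omega|$. Thus \eqref{UNIF} and its equality
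statement follow from \eqref{SUP} and item \ref{it1}.
\end{proof}

\end{document}
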